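\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\Hit{\mathcal{H}_d(S)}
\def\Hbar{\overline{\mathcal{H}}_d(S)}
\def\Mod{\mathrm{Mod}(S)}
\def\C{\mathcal{C}}
\def\m{\mathbf{m}}
\def\crs{\operatorname{cr}}
\def\sys{\operatorname{sys}}
\def\cost{\operatorname{cost}}
\def\size{\operatorname{size}}
\def\dist{\operatorname{dist}}
\def\ep{\varepsilon}

\begin{document}

\title[Completions of Pressure Metrics]{Completions of Pressure Metrics for Hitchin Components of Punctured Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

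\begin{abstract}
We prove that, for every punctured surface and every $d\ge3$, the completion of the $\mathrm{PSL}(d,\R)$ Hitchin component in the pressure metric is compact modulo the mapping class group. This is a higher rank counterpart of the Deligne--Mumford compactification, viewed as the Weil--Petersson completion of moduli space. We also show that entropy extends continuously to the completion, describe the strata of nonseparating multicurves, and identify the completion for the thrice-punctured sphere. For closed surfaces, compactness is proved for the region where entropy is bounded away from half of its maximum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a connected orientable surface of finite type and negative Euler characteristic. When $S$ has punctures, Kao \cite{Kao} used countable Markov shifts to construct a pressure metric on its Teichm\"uller space. Bray, Canary, Kao and Martone \cite{BCKM2} then did the same for its Hitchin components, extending the closed case of \cite{BCLS}. The present paper is about the completions of these metrics.

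The model is Masur's theorem \cite{Mas}: the Weil--Petersson completion of Teichm\"uller space is obtained by adding noded surfaces, and its quotient by the mapping class group is the compact Deligne--Mumford space. The search for a higher rank version is proposed in \cite{BCS} and is the stated motivation of the program surveyed in \cite{Can}; see also \cite{LZ}. The existing results concern special degenerations. Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM} showed, for closed surfaces and a family of Finsler lengths, that bending rays issuing from Fuchsian representations have finite length, and that distinct noded structures can have the same limit. Similar collapsing occurs for bordered surfaces \cite{Xu}, for metric graphs \cite{ACR}, and for quasi-Fuchsian space (work of Fioravanti, Hamenst\"adt, J\"ackel and Zhang, described in \cite{BHMM}).

A compactness theorem has to handle every degeneration. In higher rank a sequence can degenerate without pinching any curve, different subsurfaces can blow up at unrelated rates, and the equilibrium states can escape into the cusps. Our approach rests on the fact that a cusp keeps the entropy above half of its maximum. We show that, as a consequence, the equilibrium state visits each degenerating part of the surface exponentially rarely, so that this part is cheap to deform.

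We now fix notation. For $d\ge3$, the \emph{Hitchin component} $\Hit$ consists of the conjugacy classes of representations $\pi_1S\to\mathrm{PSL}(d,\R)$ that can be deformed to a $d$-Fuchsian one while loops around punctures stay unipotent. Let $\lambda_1\ge\dots\ge\lambda_d$ be the logarithms of the moduli of the eigenvalues, and put
\[
\ell_\rho(\gamma)=\kappa\,\lambda_1(\rho(\gamma)),\qquad \kappa=\tfrac{2}{d-1}.
\]
On the Fuchsian locus this is hyperbolic length. Let $R_X$ be the set of oriented closed geodesics with $\ell_\rho\le X$. The \emph{entropy} $h(\rho)$ is the exponential growth rate of $\#R_X$. One has $h\le1$ \cite{PS,CZZ2}, and $h>\frac12$ if $S$ has punctures \cite{BCKM}.

\begin{defn}[Pressure Metric]
The pressure metric $\|\cdot\|^2$ at $\rho$ is the Hessian at $\rho'=\rho$ of
\[
\frac{h(\rho')}{h(\rho)}\lim_{X\to\infty}\frac1{\#R_X}\sum_{\gamma\in R_X}\frac{\ell_{\rho'}(\gamma)}{\ell_\rho(\gamma)} .
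\]
It is a $\Mod$-invariant analytic Riemannian metric \cite{BCLS,BCKM2}. We write $\dist$ for its distance and $\Hbar$ for its completion.
\end{defn}

\begin{thmx}[Compactness]\label{A}
If $S$ has a puncture, then $\Hbar/\Mod$ is compact. If $S$ is closed, then for every $\ep>0$ the image of $\{h\ge\frac12+\ep\}$ in $\Hbar/\Mod$ has compact closure.
\end{thmx}

Theorem \ref{A} comes from upper bounds on the metric. The next two results use lower bounds, and limit how much the completion can collapse.

\begin{thmx}[Entropy]\label{B}
For every $S$ and $\ep>0$, the differential of $h$ has bounded norm on $\{h\ge\frac12+\ep\}$. In particular, if $S$ has a puncture, then $h$ extends continuously to $\Hbar$.
\end{thmx}

Let $\C$ be a multicurve with connected complement $\Sigma$. We say that $\rho_n$ \emph{converges to the noded representation} $\sigma$ if the restrictions $\rho_n|_{\pi_1\Sigma}$ converge to $\sigma$ in Fock--Goncharov coordinates and the least length of a closed curve crossing $\C$ tends to infinity. The boundary holonomies of $\sigma$ may be loxodromic, unipotent, or of any intermediate type.

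\begin{thmx}[Nonseparating Strata]\label{Cthm}
Suppose that $S$ has a puncture and that $\rho_n$ converges to such a $\sigma$.
\begin{enumerate}
\item If $d\ge4$, then $\rho_n$ converges in $\Hbar$ to a point that depends only on $\sigma$. If $d=3$, at most $2^{\#\C}$ limit points arise from $\sigma$.
\item If $\dist(\rho_n,\rho_n')\to0$, then $\ell_{\rho_n'}(\gamma)\to\ell_\sigma(\gamma)$ for every nonperipheral closed curve $\gamma$ in $\Sigma$.
\end{enumerate}
\end{thmx}

In the smallest case we obtain the whole completion.

\begin{thmx}\label{D}
If $S$ is the thrice-punctured sphere, then $\Hbar$ is the one-point compactification of $\Hit$, hence a sphere of dimension $(d-1)(d-2)$. The added point has entropy $\frac12$.
\end{thmx}

\begin{rem}\
\begin{enumerate}
\item The proof of Theorem \ref{A} identifies the Cauchy sequences. After a change of marking, every sequence has a subsequence of the form described in Proposition \ref{thick}, and a further subsequence converges.
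\item We do not determine all the identifications among boundary points. For closed surfaces we also leave open the compactness of the region $h\le\frac12+\ep$, where the exponential estimates below fail.
\end{enumerate}
\end{rem}

Section \ref{s2} collects background. Section \ref{s3} decomposes a degenerating sequence into bounded and large pieces. Section \ref{s4} builds a symbolic model that is uniform along the sequence, and Section \ref{s5} bounds the frequencies of its symbols. Theorem \ref{A} is proved in Section \ref{s6}, and the other theorems in Section \ref{s7}.

\section{Preliminary}\label{s2}

Constants $C,c>0$ may change from line to line. They may depend on $S$, on $d$, and on the sequence under discussion, but not on its index. We fix a finite area hyperbolic metric on $S$, used only to draw geodesics and to provide a circle at infinity.

\subsection{Geometry}

We use the following facts from \cite{FG,Lab,CZZ}. Each $\rho\in\Hit$ has a continuous equivariant positive map $\xi=(\xi^1,\dots,\xi^{d-1})$ from the circle to the flag variety. Any $d$ distinct points of the curve $\xi^1$ are linearly independent. The flags at the endpoints of a co-oriented geodesic determine an adapted basis, up to a positive diagonal matrix and a sign. If a path crosses two geodesics with four distinct endpoints, one after the other, then the change between their adapted bases is totally positive.

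The \emph{diameter} of a positive matrix is $\Delta(M)=\log\max M_{ij}M_{kl}/M_{il}M_{kj}$. For the change of basis above, with endpoints $x_1,x_2$ and $y_1,y_2$,
\begin{equation}\label{diam}
\Delta=\left|\log\frac{\langle\xi^{d-1}(x_1),\xi^1(y_1)\rangle\langle\xi^{d-1}(x_2),\xi^1(y_2)\rangle}{\langle\xi^{d-1}(x_1),\xi^1(y_2)\rangle\langle\xi^{d-1}(x_2),\xi^1(y_1)\rangle}\right|.
\end{equation}

Let $x_1,\dots,x_4$ be cyclically ordered, and let $\beta\in\mathbb Z_{\ge0}^4$ have sum $d-2$. The four flags give four lines in the plane $\R^d/\bigoplus\xi^{\beta_i}(x_i)$, with cross ratio $r_\beta=\frac{[12][34]}{[13][24]}\in(0,1)$. Set
\[
\mu([x_1,x_2]\times[x_3,x_4])=-\sum_\beta\log(1-r_\beta).
\]
The terms with $\beta_3+\beta_4=k-1$ telescope to the logarithm of the cross ratio of $\xi^k$ and $\xi^{d-k}$; for $k=1$ this is \eqref{diam}. Hence $\mu$ is a geodesic current without atoms, and
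\[
H(\gamma):=i(\mu,\gamma)\asymp|\lambda(\rho(\gamma))|\asymp\ell(\gamma),
\]
as in \cite{MZ}. The current assigns lengths to arcs, and geodesic representatives minimize length. Smoothing a self-intersection does not increase $H$. A cyclic shift of the four points exchanges $r$ and $1-r$. So the masses of the two boxes with corners $x_1,\dots,x_4$ bound every $|\log r_\beta|$ and $|\log(1-r_\beta)|$.

\subsection{Coordinates}\label{coords}

Given an oriented multicurve $\C$, call the components of $S\setminus\C$ \emph{pieces}. An \emph{end} of a piece is a boundary component or a puncture. We fix an ideal triangulation of each piece, spiralling towards the boundary. A geodesic in a piece is then a word in left and right turns. A \emph{fan} is a maximal run of equal turns, and it winds some number $n$ of times around an end. A \emph{switch} is a change of turn. We write $s(\gamma)$ for the number of switches of $\gamma$.

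Let $x=x_\Sigma$ be the vector of logarithmic Fock--Goncharov coordinates of a piece $\Sigma$, and put $K_\Sigma=1+|x_\Sigma|$. By \cite{FG}:
\begin{itemize}
\item Holonomies are products of one matrix for each turn. These matrices are upper or lower triangular according to the turn, and a product containing both kinds is totally positive.
\item Each nonzero entry is a sum of boundedly many exponentials of linear forms in $x$. Each diagonal entry is a single exponential.
\item The Jordan projections $\lambda_e$ of the ends are linear in $x$, and can be prescribed independently.
\end{itemize}
A point of $\Hit$ is specified by such coordinates and by gluing parameters $D_e$, $e\in\C$, in the space $\mathfrak a$ of traceless diagonal matrices. The constraints are that $\lambda_e=0$ at punctures, and that on each curve of $\C$ the two sides give the same $\lambda_e$ in the open Weyl chamber \cite{FG,BD}. Bending along $e$ translates $D_e$. The hyperplane $\mathfrak b=\{D:D_1=D_d\}$ is uniformly transverse to the closed Weyl chamber, and we write
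\[
D_e=b_e+s_e\lambda_e,\qquad b_e\in\mathfrak b,\quad s_e\in\R .
\]

\subsection{Thermodynamic Formalism}

For a function $N$ on oriented closed geodesics, put
\[
\m(N)=\limsup_{\beta\downarrow h}\ \frac{\sum_\alpha N(\alpha)e^{-\beta\ell(\alpha)}}{\sum_\alpha\ell(\alpha)e^{-\beta\ell(\alpha)}} .
\]
The denominator diverges as $\beta\downarrow h$. If $N$ counts the occurrences of something, we call $\m(N)$ its \emph{frequency}. If $N$ is given by the periods of a bounded locally H\"older potential, then the limit exists. It is the integral of that potential against the equilibrium state, normalized by $\m(\ell)=1$. This applies to the derivatives $\dot\ell$ and $\ddot\ell$ along a smooth path \cite{BCLS,BCKM,BCKM2}.

The function defining the pressure metric has a critical point on the diagonal. Differentiating it once and twice gives
\[
(\log h)'=-\m(\dot\ell),\qquad \|\dot\rho\|^2=\m(\ddot\ell)+(\log h)''-\big((\log h)'\big)^2 .
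\]
Therefore a path $\rho_\theta$, $\theta\in[0,1]$, satisfies
\begin{equation}\label{energy}
\mathrm{length}^2\le\sup_\theta\m(\ddot\ell)+2\sup_\theta|\m(\dot\ell)| .
\end{equation}
Bounding pressure length through two derivatives of $\ell$ is also the strategy of \cite{BHMM}.

Suppose that $\rho_\theta(\alpha)$ is conjugate to a cyclic product of nonnegative matrices whose entries are sums of terms $e^{f(\theta)}$. Expanding traces of powers defines a Markov chain on paths of indices. The derivative $\dot\lambda_1$ is the mean per period of $Y=\sum\dot f$. The derivative $\ddot\lambda_1$ is the mean of $\sum\ddot f$ plus the asymptotic variance per period of $Y$. A positive factor of diameter at most $\Delta$ multiplies correlations across it by at most $1-e^{-\Delta}$. This proves the following.

\begin{lem}\label{var}
Let $Y=\sum_jY_j$ with $|Y_j|\le y_j$. Suppose that the supports of $Y_j$ and $Y_{j+k}$ are separated by at least $k/10-1$ disjoint positive factors of diameter at most $\Delta$. Then the variance per period of $Y$ is at most $Ce^{\Delta}\sum y_j^2$, the sum being over one period.
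\end{lem}

\section{Degenerating Sequences}\label{s3}

For a simple closed curve $e$, let $\crs(e)$ be the least value of $H$ on closed curves that cross $e$. The next decomposition is in the spirit of \cite{MZ,BIPP}.

\begin{prop}\label{thick}
Let $\rho_n\in\Hit$. If $S$ is closed, assume that $\liminf h(\rho_n)>\frac12$ and that $\rho_n$ leaves every compact set of $\Hit/\Mod$. After passing to a subsequence and applying mapping classes, there is a multicurve $\C$, nonempty if $S$ is closed, with these properties.
\begin{enumerate}
\item $\crs(e)/(1+H(e))\to\infty$ for every $e\in\C$.
\item Every piece is of one of two kinds. In a \emph{bounded} piece, the coordinates $x_n$ converge. In a \emph{large} piece, $|x_n|\to\infty$ and $x_n/|x_n|$ converges to some $v$.
\item For a large piece $\Sigma$ there is an open convex cone $U\ni v$ with the following property. Whenever $x_\Sigma\in U$ and $K_\Sigma\ge C$, every nonperipheral closed curve $\gamma$ in $\Sigma$ satisfies
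\begin{equation}\label{piece}
\ell(\gamma)\ge c\Big(K_\Sigma\,s(\gamma)+\sum_{\text{fans}}n|\lambda_e|\Big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The multicurve.} Call $e$ \emph{$M$-wide} if $\crs(e)>M(1+H(e))$. For $M\ge1$ such curves are pairwise disjoint. Their number is bounded, so along a subsequence there are a constant $M$ and numbers $M_n\to\infty$ such that every $M$-wide curve is $M_n$-wide. After a change of marking these curves form a fixed multicurve $\C$.

If $\alpha$ crosses $e$, count the products of the elements $\alpha e^j$ with $0\le j\le J$. Since $h\le1$, this gives $\log(J+1)\le C(H(\alpha)+JH(e))$. So very short curves are $M$-wide, and all other simple closed geodesics have $H\ge c$.

\emph{A filling system.} Let $\sys$ be the least value of $H$ on nonperipheral closed curves in a piece $\Sigma$. By smoothing, it is attained on a simple curve, or on a figure-eight curve if $\Sigma$ is a pair of pants.

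Let $\delta$ be a nonperipheral simple curve in $\Sigma$. It is not $M$-wide, so it is crossed by a curve $\alpha$ with $H(\alpha)\le CH(\delta)$. If $\alpha$ leaves $\Sigma$, take an arc of $\alpha\cap\Sigma$ that crosses $\delta$, double it, and close it up around the boundary curves. These boundary curves are shorter than $\alpha$ by (1). After smoothing, we get a simple curve in $\Sigma$ that crosses $\delta$ and has length at most $CH(\delta)$.

Start with a shortest curve, and apply this repeatedly to a boundary curve of the subsurface filled so far. We obtain a filling system $\mathcal F$ of boundedly many curves with $H(\mathcal F)\le C\sys$. In a pair of pants, $\mathcal F$ is the figure-eight curve.

Let $\varphi\in\mathcal F$. Consider a subarc of a closed geodesic $\gamma\subset\Sigma$ that crosses $\varphi$ sufficiently often. Two of the crossings have the same direction, have as many crossings between them as we wish, and are joined by a subarc of $\varphi$ of $\mu$-length less than $\sys/2$. The resulting loop is nonperipheral. Indeed, it crosses $\varphi$ if $\varphi$ is simple, and it follows a geodesic through many crossings if $\varphi$ is a figure-eight. So the subarc of $\gamma$ has length at least $\sys/2$. Therefore
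\begin{equation}\label{width}
H(\gamma)\ge c\,\sys\cdot i(\gamma,\mathcal F).
\end{equation}
In particular the curves of $\mathcal F$ meet boundedly often, and we may assume that $\mathcal F$ is independent of $n$.

If $S$ is closed and $\C=\emptyset$, then $h\cdot\sys\le C$ by \cite{MZ}. So $\mathcal F$ has bounded length, and the sequence stays in a compact set. This case was excluded.

\emph{Coordinates.} Consider a box whose corners are vertices of the lifted triangulation. Each of its geodesics enters the lift of $\Sigma$, and so crosses a lift of $\mathcal F$. By compactness, finitely many fundamental segments of these lifts suffice. The mass of the box is thus at most $CH(\mathcal F)$.

An edge coordinate has the form $\pm\log(r_\beta/(1-r_\beta))$. A triple ratio is computed in a projective plane. By Ceva's theorem it is a product of three cross ratios of pencils, formed with a fourth vertex. Each factor is, up to sign and inversion, $r_\beta$, $1-r_\beta$ or their quotient. Hence $K_\Sigma\le C(1+\sys)$, and the reverse bound is clear. Passing to a subsequence gives (2).

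\emph{The inequality.} Each switch occurs in a fixed compact part of the interior of $\Sigma$, so $i(\gamma,\mathcal F)\ge c\,s(\gamma)$. In a large piece, \eqref{width} now gives $\ell_{x_n}(\gamma)\ge c|x_n|s(\gamma)$.

Suppose first that all fans of $\gamma$ wind at most a fixed number of times. Then $\gamma$ has $O(s(\gamma))$ turns. Replacing sums of exponentials by maxima changes $\ell_x(\gamma)$ by $O(s(\gamma))$. The resulting function of $x$ is homogeneous and $Cs(\gamma)$-Lipschitz. So $\ell_x(\gamma)\ge c|x|s(\gamma)$ for large $x$ in a cone around $v$.

In general, a fan with $n$ windings has a self-intersection at which $n-O(1)$ windings split off. Smoothing these reduces us to the first case and gains $(n-O(1))H(e)$ for each fan. Since $|\lambda_e|\le CK_\Sigma$, this proves \eqref{piece}.
\end{proof}

\section{A Symbolic Model for Degenerating Sequences}\label{s4}

Fix a sequence as in Proposition \ref{thick}. We need an approximate formula for lengths whose errors at an end $e$ depend only on $|\lambda_e|$. Eigenbases are unsuitable, since they degenerate when eigenvalues collide.

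\subsection{Frames}

Take a lift of an end $e$, with stabilizer generated by $\eta$. Let $z_0$ be a vertex joined to it by an edge, and put $z_j=\eta^jz_0$. Choose $v_j=\rho(\eta)^jv_0\in\xi^1(z_j)$ with $|\det(v_0,\dots,v_{d-1})|=1$. The basis $o=(v_0,\dots,v_{d-1})$ and its translates under $\pi_1S$ are called \emph{frames}. Each frame defines Euclidean norms $\|\cdot\|_o$ on vectors and covectors.

Write $A\sim B$ if $|\log(A/B)|\le C(1+|\lambda_e|)$. In the frame $o$, the map $\rho(\eta)$ is a companion matrix, so $\|\rho(\eta)^{\pm1}\|_o\sim1$. Let $\Pi_j=\det(v_j,\dots,v_{j+d-2},\,\cdot\,)$. For $n\ge0$,
\begin{equation}\label{schur}
|\langle\Pi_j,v_{j+d-1+n}\rangle|=h_n(e^{\lambda_e}),\qquad|\langle\Pi_j,v_{j-1-n}\rangle|=h_n(e^{-\lambda_e}),
\end{equation}
where $h_n$ is the complete homogeneous symmetric polynomial. For bounded $j$, any $d$ consecutive $v_j$ or $\Pi_j$ form a basis whose distortion is $\sim1$.

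Fix a large integer $m$. The \emph{windows} of $o$ are the arcs $W(o)=[z_{-m},z_m]$ and $W'(o)=[z_{-m-d},z_{m+d}]$.

\begin{lem}\label{harnack}
Let $\Pi$ be a covector vanishing at $d-1$ points of $\xi^1$, and let $y$ be a vector on $\xi^1$. Suppose that the $d-1$ points lie in $W(o)$ and $y$ lies outside $W'(o)$, or vice versa. Then $|\langle\Pi,y\rangle|\sim\|\Pi\|_o\|y\|_o$.
\end{lem}

\begin{proof}
Let the $d-1$ points range over one arc and $y$ over a disjoint arc. Determinants of $d$ ordered points of the curve have constant sign. By the three-term Pl\"ucker relation, the mixed second difference of $\log|\langle\Pi,y\rangle|$, in $y$ and in any one of the $d-1$ points, therefore has a constant sign.

So every mixed difference is bounded by the one for the extreme configuration. We may take that configuration to consist of two of the $\Pi_j$ and two of the $v_j$, with bounded indices. By \eqref{schur} it is $O(1+|\lambda_e|)$. Hence $|\langle\Pi,y\rangle|\sim a(\Pi)a'(y)$ for some functions $a,a'$, which we normalize to be $\sim1$ on the $\Pi_j$ and $v_j$ with bounded indices. Each of the two ranges contains $d$ consecutive elements of this kind. Testing against them gives $a(\Pi)\sim\|\Pi\|_o$ and $a'(y)\sim\|y\|_o$.
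\end{proof}

A geodesic that runs through a fan has an \emph{arrival frame} and a \emph{departure frame} there. They are the frames whose intervals $[z_0,z_1)$ contain the far endpoints of the first and last edges of the fan. A crossing of $\C$ likewise has an arrival frame on one side and a departure frame on the other. We use frames at all crossings and at certain \emph{deep} fans, meaning fans with at least $n_0$ windings. Here $n_0$ is a large constant, chosen after $m$. Define
\[
\cost(o,o')=\kappa\log\max_v\frac{\|v\|_o}{\|v\|_{o'}} .
\]
Costs are subadditive. Frames have determinant $\pm1$, so $0\le\cost(o',o)\le(d-1)\cost(o,o')$.

\begin{lem}\label{additive}
Let a geodesic meet the frames $o$ and $o'$ in this order, at ends $e$ and $e'$. Let $y$ span $\xi^1$ at its forward endpoint. Then
\[
\cost(o,o')=\kappa\log\frac{\|y\|_o}{\|y\|_{o'}}+O(1+|\lambda_e|+|\lambda_{e'}|).
\]
\end{lem}

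\begin{proof}
First let $o$ be a departure frame and $o'$ a later arrival frame. Distinct lifts of ends have disjoint collars or horoballs. So for large $m$ the windows $W(o)$ and $W(o')$ together cover the circle. The forward endpoint lies outside $W'(o')$, hence in $W(o)$. Take $d$ consecutive covectors $\Pi_j$ of $o$ whose points lie just outside $W'(o)$, hence in $W(o')$. Lemma \ref{harnack}, applied in both frames, shows that $\|y\|_o$, $|\langle\Pi_j,y\rangle|$ and $\|\Pi_j\|_{o'}\|y\|_{o'}$ agree up to the permitted error. Since $\kappa\log\max_j\|\Pi_j\|_{o'}$ is the cost up to the same error, the claim follows.

Next let $o$ and $o'$ belong to the same deep fan or crossing. Then $W'(o)$ and $W'(o')$ are disjoint, and the forward endpoint lies in $W(o')$. Argue in the same way with $d$ consecutive $\Pi_j$ inside $W(o)$.

A general pair is a composition of at most three such pairs. Subadditivity gives the upper bound on the cost, and the lower bound is trivial.
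\end{proof}

Along a closed geodesic, the quantities $\kappa\log(\|y\|_o/\|y\|_{o'})$ add up exactly to $\ell$. Thus the length of a closed curve, or the cost of a path, is the sum of the costs of its parts, with error $O(1+|\lambda_e|)$ for each cut made at $e$.

\begin{lem}\label{costs}
Write $\lambda=\lambda_e$.
\begin{enumerate}
\item A fan with $n\ge n_0$ windings has cost at least $2\log n+cn|\lambda|-C(1+|\lambda|)$, and at most $2\log n+C(1+n|\lambda|)$.
\item The crossings of $e$ in a given direction, between given edges, are indexed by a twist $n\in\mathbb Z$. Their costs are
\[
\kappa\log\sum_i\frac{e^{\pm(D_e+n\lambda)_i}}{\prod_{j\ne i}|e^{\lambda_i}-e^{\lambda_j}|}+O(1+|\lambda|)
\ \ge\ 2\log^+\frac1{|\lambda|}+c|b_e|+c|n+s_e||\lambda|-C(1+|\lambda|).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{schur}, $\|\rho(\eta)^{\pm n}\|_o\sim h_n(e^{\pm\lambda})$. The polynomial $h_n$ has about $n^{d-1}$ terms, each at most $e^{Cn|\lambda|}$ here. A fixed fraction of them is at least $e^{cn|\lambda|}$. This proves (1).

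The map $G$ carrying a frame on one side of $e$ to a frame on the other side commutes with $\rho(\eta)$. Its eigenvalues have moduli $e^{(D_e)_i}$; this fixes the origin of the gluing parameter. Their signs alternate, by positivity. Write $G\rho(\eta)^n$ as a polynomial in $\rho(\eta)$ by Lagrange interpolation. Its norm is comparable to its largest coefficient. All coefficients are bounded by the displayed sum, up to a factor $\sim1$. The leading coefficient equals that sum up to sign, because the denominators in Lagrange's formula also alternate. The inverse map gives the other direction.
\end{proof}

\subsection{Blocks}\label{blocks}

Pass to a subsequence along which each $\lambda_e$ converges or tends to infinity. Call $e$ a \emph{station} if $\lambda_e$ converges, and \emph{small} if $\lambda_e\to0$. Punctures are small stations. An end that is not a station borders only large pieces.

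For $e\in\C$, let $E_e$ be the least cost of a crossing of $e$. Let $A$ and $B$ be the pieces on its two sides, and put
\[
R_e=K_A+K_B+E_e .
\]
Each side contains an arc from $e$ to itself of cost $O(K)$, by Lemma \ref{additive} applied to a fixed closed curve in that piece. Joining two such arcs by two crossings shows that $\crs(e)\le C(R_e+|\lambda_e|)$. So $R_e/(1+|\lambda_e|)\to\infty$ along the sequence.

\begin{defn}
A representation is \emph{admissible} if $h\ge\frac12$ and the following hold, with a sufficiently large constant $M$.
\begin{itemize}
\item On bounded pieces its coordinates are close to $\lim x_n$. On large pieces they lie in $U$, with $K\ge M$.
\item At stations $\lambda_e$ is close to its limit, and at other ends $|\lambda_e|\ge1$.
\item $R_e\ge M(1+|\lambda_e|)$ for all $e\in\C$.
\end{itemize}
\end{defn}

The $\rho_n$ are eventually admissible. All constants below are uniform over admissible representations.

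A \emph{passage} is a deep fan around a station or a crossing of a station. Passages cut a geodesic into \emph{segments}. Passages and segments are the \emph{blocks} of our model, and cutting between blocks produces errors $O(1)$. A segment either stays in a bounded piece or stays in the union of the large pieces. In the second case we call it a \emph{link}.

A link consists of arcs in large pieces, joined by crossings of curves that are not stations. The \emph{size} of such an arc is $K_\Sigma s+\sum n|\lambda_e|$, as in \eqref{piece}. The size of a crossing is its cost. The size of a link is the sum of the sizes of its parts.

\begin{lem}\label{links}
Every link has $\cost\ge c\cdot\size$, and
\[
\sum_{\size\ge r}e^{-\cost/2}\le Ce^{-cr}.
\]
\end{lem}

\begin{proof}
Follow an arc, make a deep turn, retrace the arc, and make another deep turn. Apply \eqref{piece} to this closed curve. Since reversing a path multiplies its cost by at most $d-1$, the arc has cost at least $c\cdot\size-C(1+|\lambda_e|+|\lambda_{e'}|)$, where $e,e'$ are its ends.

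Now add the costs using Lemma \ref{additive}. The errors at a crossing of $e$ are $O(1+|\lambda_e|)$. That crossing and its two neighboring arcs have total size at least $R_e$. So the errors are absorbed when $M$ is large, which proves the first claim.

For the second claim, sum $e^{-c\cdot\size}$ one symbol at a time. Each switch has boundedly many choices and a factor $e^{-cK}$. A fan inside a link either has $n<n_0$ or has $|\lambda_e|\ge1$, so summing over $n$ gives a constant. Summing over the twist at a crossing gives at most $e^{C(1+|\lambda_e|)}$ by Lemma \ref{costs}, and this is absorbed as before.
\end{proof}

The same estimate shows that closed geodesics with no passage that avoid the bounded pieces contribute a convergent series at exponent $\frac12$. This remains true with polynomial weights in the size. We ignore these geodesics when computing $\m$.

\section{Frequencies of Blocks}\label{s5}

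The \emph{weight} of a set of blocks at exponent $\beta$ is $\sum e^{-\beta\cost}$. The following estimate needs no information about mixing. This matters because several pieces and cusps may compete for the equilibrium state.

\begin{prop}\label{freq}
If a set $\mathcal E$ of blocks has weight $w$ at exponent $h$, then its frequency is at most $Cw^c$. The bound holds for the quotient defining $\m$ at every $\beta$ in an interval $(h,h+\delta_0)$ that is independent of $\mathcal E$. In particular, such bounds may be summed over countably many sets.
\end{prop}

\begin{proof}
Each deep fan has large cost, because $n_0$ is large. Each crossing, together with its neighboring segments, has cost at least $cR_e$. By Lemma \ref{additive}, a sequence of blocks of cost $X$ therefore has at most $C(1+X)$ blocks. The number of blocks of a closed geodesic is likewise at most $C\ell$, so we may assume that $w$ is small.

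The \emph{state} at a junction of two blocks is its co-oriented edge, together with the end at which the passage occurs and whether it begins or finishes there. There are boundedly many states. A \emph{loop} is a sequence of blocks returning to its initial state. Let $A(X)$ count the loops at a given state with cost in $[X,X+1]$.

Concatenating $k$ of these loops gives a closed curve of length at most $k(X+1)$. A given curve arises in at most $k(C(1+X))^k$ ways. Letting $k\to\infty$ gives
\[
A(X)\le C(1+X)e^{hX}.
\]
So for $0<\delta\le1$ the loops have weight at most $C\delta^{-2}$ at exponent $h+\delta$.

The set of all single blocks satisfies the same bound. For fans and crossings this follows from Lemma \ref{costs} and $h\ge\frac12$. For links it is Lemma \ref{links}. A segment in a bounded piece can be completed to a loop at bounded cost.

Any sequence of blocks splits into boundedly many loops and single blocks: cut at the last visit to the current state, take one more block, and repeat. Hence all sequences of blocks together have weight at most $C\delta^{-C}$ at exponent $h+\delta$.

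Let $N(\alpha)$ count the blocks of $\alpha$ in $\mathcal E$. Cutting $\alpha$ at these blocks gives, for $k\ge1$,
\[
\sum_{N(\alpha)=k}e^{-(h+\delta)\ell(\alpha)}\le(Cw\delta^{-C})^k .
\]
Choose $\delta=Cw^c$ so that the bracket is at most $\delta/10$. Geodesics with $N\le\delta\ell$ contribute at most $\delta$ to the quotient defining $\m(N)$. For the others, $Ne^{-\beta\ell}\le Ne^Ne^{-(h+\delta)\ell}$, and the sum of these terms is at most $C\delta$. The denominator exceeds $1$ for $\beta$ near $h$, and the claim follows.
\end{proof}

\begin{lem}\label{gap}
If a bounded piece has a small end, then $h\ge\frac12+c$.
\end{lem}

\begin{proof}
Follow a fixed segment from this end to itself by a fan with $n_0\le n\le1/|\lambda_e|$ windings. These loops cost at most $2\log n+C$ and concatenate freely. Their weight at exponent $\frac12+c$ exceeds $1$ when $c$ and $|\lambda_e|$ are small.
\end{proof}

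For $e\in\C$, put $Q_e=K_A+K_B+|b_e|$ if $e$ is small and borders a large piece. Otherwise put $Q_e=R_e$. In both cases $Q_e/(1+|\lambda_e|)\to\infty$ along the sequence.

\begin{cor}\label{rare}\
\begin{enumerate}
\item Links of size at least $r$ have frequency at most $Ce^{-cr}$.
\item Fans with at least $r$ windings around a station $e$ have frequency at most $Ce^{-cr|\lambda_e|}$. If $e$ is an end of a bounded piece, their frequency is at most $Cr^{-c}e^{-cr|\lambda_e|}$.
\item Crossings of $e\in\C$ have frequency at most $Ce^{-cQ_e}$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (1) and (2) follow from Proposition \ref{freq} and Lemmas \ref{links}, \ref{costs} and \ref{gap}.

If $e$ is not a station, a link crossing it has size at least $R_e$, so (3) follows from (1).

Let $e$ be a station. By Lemma \ref{costs}, its crossings have weight at most $Ce^{-c|b_e|}$ at exponent $\frac12$. Their weight at exponent $h$ is at most $Ce^{-cE_e}$ if $e$ is not small, or if $h\ge\frac12+c$. By Lemma \ref{gap}, the latter holds when $e$ is small and borders a bounded piece. Finally, if $e$ borders a large piece $\Sigma$, then each crossing is adjacent to a link of size at least $K_\Sigma$. Taking the geometric mean of the available bounds proves (3).
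\end{proof}

\section{Compactness of the Completion}\label{s6}

We first bend far along $\C$. After that the pieces can be deformed almost independently.

\begin{lem}[Bending]\label{bend}
For each $e\in\C$, choose a unit vector $Z_e\in\mathfrak b$ with $\langle Z_e,b_e\rangle\ge0$. Starting at $\rho_n$, replace each $b_e$ in turn by $b_e+TZ_e$. The length of this path and the total variation of $h$ along it tend to $0$ as $n\to\infty$, uniformly in $T\ge0$.
\end{lem}

\begin{proof}
By Lemma \ref{costs}, bending by $tZ_e$ lowers the cost of a crossing by at most $C(t+1+|\lambda_e|)$. It also leaves that cost at least $ct-C(1+|\lambda_e|)$. So
\[
R_e(t)\ge c(R_e(0)+t),\qquad Q_e(t)\ge c(Q_e(0)+t).
\]
The path is thus admissible as long as $h\ge\frac12$.

In the eigenbases of the lifts of $e$, the holonomy of a curve crossing $e$ is a cyclic product of diagonal matrices and totally positive matrices. Only the diagonal matrices depend on $t$. Each positive matrix compares two consecutive lifts. The second lift lies within a fundamental domain for the stabilizer of the first, so by \eqref{diam} the matrix has diameter at most $C|\lambda_e|$. Lemma \ref{var} gives
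\[
|\dot\ell(\alpha)|+|\ddot\ell(\alpha)|\le e^{C(1+|\lambda_e|)}\,i(\alpha,e).
\]
By Corollary \ref{rare}(3) and \eqref{energy}, the part of the path with $t\in[j,j+1]$ has length at most
\[
\exp\big(C(1+|\lambda_e|)-c(Q_e(0)+j)\big).
\]
The variation of $h$ on this part obeys the same bound. The sum over $j$ tends to $0$ with $n$. For closed $S$, this also shows by continuity that $h$ stays above $\frac12$.
\end{proof}

\begin{lem}[Deforming the Pieces]\label{deform}
Let $x(\theta)$, $\theta\in[0,1]$, be an affine path of coordinates. Assume that $|\dot x_\Sigma|\le1$ on bounded pieces and that $|\dot\lambda_e|\le C|\lambda_e|$ at stations. Let $s_e$ and $b_e=b'_e+TZ_e$ be affine in $\theta$ as well, with $Z_e(\theta)\in\mathfrak b\setminus\{0\}$. Suppose that the path is admissible for large $T$. Then, as $T\to\infty$, the upper limits of its length and of the variation of $h$ are at most
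\[
C\sum_{\Sigma\ \mathrm{bounded}}|\dot x_\Sigma|^{c}+C\sum_{\Sigma\ \mathrm{large}}(1+|\dot x_\Sigma|)\sup_\theta e^{-cK_\Sigma}.
\]
\end{lem}

\begin{proof}
Write the holonomy of a closed geodesic as the product of its turn matrices. At a crossing, replace the two infinite fans by the corresponding change of basis. This has the form $Pe^{\pm(D_e+n\lambda_e)}P'$, with $P$ and $P'$ nonnegative and smooth in $\theta$. Split the sum $Y$ of Section \ref{s2} into the three parts below. The variance of $Y$ is at most three times the sum of their variances.

In a fan the matrices are triangular of one type, so an index path changes its index at most $d-1$ times. A fan with $n$ windings around $e$ therefore contributes at most
\begin{equation}\label{fan}
C(|\dot x_\Sigma|+n|\dot\lambda_e|).
\end{equation}

\emph{Fans in bounded pieces.} At each switch there is a positive factor of bounded diameter. Such factors contract uniformly, so these fans have frequency at most $C$, and Lemma \ref{var} applies with $\Delta\le C$. By Corollary \ref{rare}(2), the sums of $n$ and of $n^2$ over fans around a boundary curve $e$ satisfy
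\[
\m\Big(\sum n\Big)\le C|\lambda_e|^{c-1},\qquad\m\Big(\sum n^2\Big)\le C|\lambda_e|^{c-2}.
\]
At punctures $\dot\lambda_e=0$. Since $|\dot\lambda_e|\le C|\lambda_e|$, this part contributes at most $C\sum|\dot x_\Sigma|^c$ to both terms of \eqref{energy}.

\emph{Blocks in large pieces that neither contain nor adjoin a crossing.} These are deep fans around stations, and links between two such fans. We claim that the matrix from the edge preceding a deep fan to the edge following it has diameter at most $C$.

Indeed, the endpoints of the first edge lie in the window $W(o)$ of the arrival frame, and those of the second lie outside $W'(o)$. At a vertex $z$, the hyperplane $\xi^{d-1}(z)$ is a limit of hyperplanes spanned by nearby points of $\xi^1$. To see this, apply powers of the stabilizer of $z$ to one such hyperplane. So the claim follows from Lemma \ref{harnack} and \eqref{diam}, and Lemma \ref{var} applies with $\Delta\le C$.

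A link in $\Sigma$ has size at least $K_\Sigma$. By \eqref{fan} it contributes at most $C|\dot x_\Sigma|\size$, so we can use Corollary \ref{rare}(1). Each deep fan adjoins such a link. Hence the fans with at least $r$ windings have frequency at most $Ce^{-cK_\Sigma}e^{-cr|\lambda_e|}$. Using $|\dot\lambda_e|\le C|\lambda_e|$ again, this part contributes at most $C\sum(1+|\dot x_\Sigma|)^2e^{-cK_\Sigma}$.

\emph{The remaining terms.} These are the crossings of stations, and the blocks in large pieces that contain or adjoin a crossing. Here constants may depend on the path $x(\theta)$, though not on $T$.

With such constants, every switch gives a factor of bounded diameter. The first two derivatives of the exponents in a block are bounded by a polynomial in $T$ and in its size, winding number or twist. For fans around punctures the bound is independent of the winding number. All these blocks have frequency $O(e^{-cT})$ by Corollary \ref{rare}(3). Their tails in the other parameters are exponentially small, by Proposition \ref{freq} and Lemmas \ref{costs} and \ref{links}. So this part tends to $0$ as $T\to\infty$.

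Now apply \eqref{energy} and the identity $(\log h)'=-\m(\dot\ell)$.
\end{proof}

\begin{thm}[Theorem \ref{A}]\label{cauchy}
A sequence as in Proposition \ref{thick} has a Cauchy subsequence.
\end{thm}

\begin{proof}
Take the subsequence of Section \ref{blocks}. Passing to a further subsequence, choose unit vectors $Z_e\in\mathfrak b$ that satisfy the hypothesis of Lemma \ref{bend} for all $n$. Fix large indices $n$ and $n'$. We join $\rho_n$ to $\rho_{n'}$ in three steps, with parameters $T\gg t\gg1$.

\emph{Step 1.} Bend both representations by $TZ_e$ along every $e\in\C$. By Lemma \ref{bend}, the length is $o(1)$ as $n,n'\to\infty$.

\emph{Step 2.} For each large piece choose a bounded vector $y_n$ that has the same $\lambda_e$ as $x_n$ at stations, and $\lambda_e=0$ at the other ends. Move along
\[
x_n(\tau)=y_n+\tau(x_n-y_n),\qquad1\le\tau\le t,
\]
keeping the bounded pieces and the parameters $b_e,s_e$ fixed. This path stays in $U$. It fixes $\lambda_e$ at stations and multiplies it by $\tau$ at the other ends, so the boundary data continue to match.

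Apply Lemma \ref{deform} to each dyadic interval of $\tau$. For large $T$, the total length is at most
\[
o(1)+C\sum_{\Sigma\text{ large}}\sum_{j\ge0}2^jK_\Sigma e^{-c2^jK_\Sigma}.
\]
Here $K_\Sigma$ is evaluated at $\rho_n$, so the sum is $o(1)$. Do the same for $n'$.

\emph{Step 3.} Interpolate linearly between the two results, in the coordinates $x$, $b_e$ and $s_e$. The cones $U$ and the Weyl chamber are convex, so the coordinates stay in the allowed range. Since both endpoints have $\lambda_e$ in the Weyl chamber,
\[
|\lambda_e(\theta)|\ge c\min(\theta,1-\theta)\,|\lambda_e(1)-\lambda_e(0)| .
\]
Subdivide $[0,1]$ dyadically towards both endpoints. We can stop after finitely many subdivisions, because at stations of $\C$ the vector $\lambda_e$ is nonzero and independent of $t$. On each resulting interval the hypothesis $|\dot\lambda_e|\le C|\lambda_e|$ holds after rescaling.

Apply Lemma \ref{deform} to each interval. On large pieces $K_\Sigma\ge ct$ and $|\dot x_\Sigma|\le C_{n,n'}t$, so their contribution tends to $0$ as $t\to\infty$. The bounded pieces contribute at most
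\[
C\sum_{\Sigma\text{ bounded}}\sum_{j\ge0}\big(2^{-j}|x_n-x_{n'}|\big)^c=o(1).
\]

For closed $S$, the variation of $h$ in all three steps is $o(1)$ for as long as $h\ge\frac12$. By continuity, $h$ therefore stays above $\frac12$, and the paths are admissible throughout. Thus $\dist(\rho_n,\rho_{n'})\to0$.
\end{proof}

It follows that $\Hit/\Mod$ is totally bounded when $S$ has punctures, and that the image of $\{h\ge\frac12+\ep\}$ is totally bounded when $S$ is closed. Since $\Hbar/\Mod$ is complete, Theorem \ref{A} follows.

\section{Entropy and Boundary Strata}\label{s7}

The lower bounds come from an observable that detects the variation of $h$, or of a single length, and ignores the rest of the representation.

\begin{prop}\label{gradient}
Let $\rho_n$ be as in Proposition \ref{thick}, with $\liminf h(\rho_n)>\frac12$. After passing to a subsequence, there is a bounded piece $\Sigma$ with the following property. For every nonperipheral closed curve $\gamma$ in $\Sigma$, there is a constant $C$ such that
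\[
|dh(v)|+|d\ell(\gamma)(v)|\le C\|v\|\qquad\text{for all $n$ and all }v\in T_{\rho_n}\Hit .
\]
\end{prop}

\begin{proof}
\emph{A piece with positive frequency.} Say $h\ge\frac12+\ep$. By Lemmas \ref{costs} and \ref{links}, the links and passages of cost at least $r$ have weight at most $Ce^{-\ep r/2}$. So their frequencies have exponential tails in the cost. By Corollary \ref{rare}, the frequencies of links, of crossings, and of fans in large pieces tend to $0$. A segment in a bounded piece costs at most $C$ times its number of switches.

Since $\ell$ is at most the sum of the costs of the blocks, and $\m(\ell)=1$, some bounded piece $\Sigma$ has switches with frequency at least $c$.

\emph{Sites.} Represent $\gamma$ by a loop based at a co-oriented edge. Choose a nonperipheral loop $a$ at the same edge that does not commute with $\gamma$. Both have totally positive holonomy, and these holonomies converge as $n\to\infty$.

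Fix large integers $I$ and $N$. A \emph{site} of a geodesic is an occurrence of a word $a^N\gamma^ia^N$ with $0\le i\le I$. Inserting such a word at a switch in $\Sigma$ changes length by a bounded amount. So sites have frequency $\nu\ge c$. Also $\nu\le C$.

Condition on everything at a site except $i$. The past gives a positive covector $p$, and the future gives a positive vector $q$. By the Gibbs property, the conditional law $\pi_i$ of $i$ is proportional to $k_i^{-\kappa h}$, where
\[
k_i=\langle p,\rho(\gamma)^iq\rangle=\sum_{j=1}^dA_je^{i\lambda_j},\qquad\lambda=\lambda(\rho(\gamma)).
\]
For large $N$, the pair $(p,q)$ is projectively close to the pair of Perron eigenvectors of $\rho(a)$.

At that pair, in the limit $n\to\infty$, we have $A_1\ne0$ and $A_1\ne k_0$. Indeed, $A_1/k_0$ is the cross ratio of the axes of $a$ and $\gamma$, which is not $1$ by total positivity. So the entire function $k(z)=\sum A_je^{z\lambda_j}$ is not a single exponential, and it has complex zeros. Consequently $k\log k$ is not an exponential polynomial. The same holds for its restriction to the nonnegative integers, by uniqueness of Dirichlet expansions. For large $I$, the $2d+1$ vectors
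\begin{equation}\label{basis}
(e^{i\lambda_j})_i,\qquad(ie^{i\lambda_j})_i,\qquad(k_i\log k_i)_i
\end{equation}
in $\R^{I+1}$ are therefore linearly independent. We fix $I$ first and then $N$, so that this holds uniformly for all sites and all large $n$. Rescaling $p$ or $q$ does not affect it.

\emph{The observable.} Choose numbers $u_i$, bounded and Lipschitz in $([p],[q])$, with the following property. The functional $f\mapsto\sum u_if_i/k_i$ takes the value $1$ on $(k_i\log k_i)$ and vanishes on the other vectors in \eqref{basis}. In particular $\sum u_i=0$. Give each site the value $u_i/\pi_i$, and let $\Theta$ be the sum of these values over the sites of a geodesic. Each site has conditional mean zero.

Let $\rho_t$ be a path with velocity $v$, and keep $\Theta$ fixed as a function of geodesics. The vector $(\dot k_i)$ lies in the span of the first $2d$ vectors in \eqref{basis}. Differentiating the conditional laws gives
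\begin{equation}\label{response}
\frac{d}{dt}\m_t(\Theta)=-\kappa\int\sum_iu_i\Big(\dot h\log k_i+h\frac{\dot k_i}{k_i}\Big)=-\kappa\,\nu\,\dot h .
\end{equation}
The integral is over sites. The derivative of their marginal law does not appear, because the conditional mean is zero.

Changing $i$ at one site creates, destroys or overlaps only boundedly many other sites. It changes the value at the $k$-th site away by $O(e^{-ck})$. This is because the two sites are separated by at least $ck$ copies of the positive matrix $\rho(a)$, and all other factors are nonnegative.

So the sum over any interval of sites changes by at most $C$. Since each site has conditional mean zero, its correlation with such a sum is at most $C$. Hence $\Theta$ has asymptotic variance at most $C$.

The left side of \eqref{response} is, up to sign, the asymptotic covariance of $\Theta$ with $\frac d{dt}(h\ell)$. The asymptotic variance of $\frac d{dt}(h\ell)$ is $h\|v\|^2$. The Cauchy--Schwarz inequality now gives $|\dot h|\le C\|v\|$.

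For $\ell(\gamma)$, choose $u_i$ so that the functional takes the value $1$ on $(iA_1e^{i\lambda_1})$ and vanishes on the other $2d$ vectors in \eqref{basis}. The right side of \eqref{response} becomes $-h\nu\dot\ell(\gamma)$, and the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\|dh\|\to\infty$ along a sequence with $h\ge\frac12+\ep$. The metric is Riemannian, so the sequence leaves every compact set of $\Hit/\Mod$. Propositions \ref{thick} and \ref{gradient} then give a contradiction. Thus $\max(h,\frac12+\ep)$ is Lipschitz for every $\ep$. For punctured $S$ these functions converge uniformly to $h$ as $\ep\to0$, so $h$ is uniformly continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
The sequence has the form described in Proposition \ref{thick}, with a single bounded piece $\Sigma$. This piece contains a puncture, so $h\ge\frac12+c$ by Lemma \ref{gap}.

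(1) Run the proof of Theorem \ref{cauchy} for terms of two sequences converging to $\sigma$, now choosing $Z_e$ separately for each term. If $d\ge4$, then $\mathfrak b\setminus\{0\}$ is connected. By Lemma \ref{deform}, we can change $Z_e$ along a polygonal path in it, with length tending to $0$ as $T\to\infty$. So the two sequences have the same limit. If $d=3$, then $\mathfrak b$ is a line, and the limit depends only on the signs of the $Z_e$.

(2) Let $\mathcal F$ be a system of nonperipheral curves that fills $\Sigma$ and contains $\gamma$. We claim that the lengths of its curves have bounded differentials on each set
\[
\{\ell(\mathcal F)\le L,\ h\ge\tfrac12+\ep\}.
\]
Otherwise, apply Proposition \ref{thick} to a sequence of counterexamples. Its wide curves cannot cross $\mathcal F$, so they belong to $\C$. Hence there is only one piece. After the change of marking, the curves of $\mathcal F$ still have bounded length in that piece. So the piece is bounded, and these curves range over a finite set. Proposition \ref{gradient} gives a contradiction.

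Now join $\rho_n$ to $\rho_n'$ by paths whose lengths tend to $0$. By Theorem \ref{B} and the claim, these paths stay in one such set, and $\ell(\gamma)$ varies by $o(1)$ along them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Here $\Hit$ is a vector space of dimension $(d-1)(d-2)\ge2$, and there are no curves to cut along. Applying Proposition \ref{thick} to a sequence along a ray shows that every direction $v$ has a cone $U$ as in part (3).

By the proof of Theorem \ref{cauchy}, all sequences that diverge with limiting direction $v$ have the same limit in $\Hbar$. By Lemma \ref{deform}, this limit is locally constant in $v$. The sphere of directions is compact and connected, so all divergent sequences have one and the same limit. This limit is not in $\Hit$, because the metric is Riemannian. Hence $\Hbar$ is the one-point compactification.

A divergent sequence has no bounded piece. Its entropy therefore tends to $\frac12$, by Proposition \ref{gradient}.
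\end{proof}

\begin{thebibliography}{BCKM23}

\bibitem[ACR23]{ACR} T. Aougab, M. Clay and Y. Rieck, \emph{Thermodynamic metrics on outer space}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 729--793.

\bibitem[BCKM22]{BCKM} H. Bray, R. Canary, L.-Y. Kao and G. Martone, \emph{Counting, equidistribution and entropy gaps at infinity with applications to cusped Hitchin representations}, J. Reine Angew. Math. \textbf{791} (2022).

\bibitem[BCKM23]{BCKM2} H. Bray, R. Canary, L.-Y. Kao and G. Martone, \emph{Pressure metrics for cusped Hitchin components}, Adv. Math. \textbf{435} (2023).

\bibitem[BCLS15]{BCLS} M. Bridgeman, R. Canary, F. Labourie and A. Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. \textbf{25} (2015), 1089--1179.

\bibitem[BCS18]{BCS} M. Bridgeman, R. Canary and A. Sambarino, \emph{An introduction to pressure metrics for higher Teichm\"uller spaces}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 2001--2035.

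\bibitem[BD14]{BD} F. Bonahon and G. Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. \textbf{163} (2014), 2935--2975.

\bibitem[BHMM24]{BHMM} P.-L. Blayac, U. Hamenst\"adt, T. Marty and A. E. Monti, \emph{Hitchin grafting representations II: Dynamics}, arXiv:2407.07748.

\bibitem[BIPP21]{BIPP} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. \textbf{123} (2021).

\bibitem[Can22]{Can} R. Canary, \emph{Hitchin representations of Fuchsian groups}, EMS Surv. Math. Sci. \textbf{9} (2022), 355--388.

\bibitem[CZZ22a]{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Cusped Hitchin representations and Anosov representations of geometrically finite Fuchsian groups}, Adv. Math. \textbf{404} (2022).

\bibitem[CZZ22b]{CZZ2} R. Canary, T. Zhang and A. Zimmer, \emph{Entropy rigidity for cusped Hitchin representations}, preprint, 2022.

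\bibitem[FG06]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 1--211.

\bibitem[Kao20]{Kao} L.-Y. Kao, \emph{Pressure metrics and Manhattan curves for Teichm\"uller spaces of punctured surfaces}, Israel J. Math. \textbf{240} (2020), 567--602.

\bibitem[Lab06]{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem[LZ21]{LZ} J. Loftin and T. Zhang, \emph{Coordinates on the augmented moduli space of convex $\mathbb{RP}^2$ structures}, J. Lond. Math. Soc. \textbf{104} (2021).

\bibitem[Mas76]{Mas} H. Masur, \emph{Extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976), 623--635.

\bibitem[MZ19]{MZ} G. Martone and T. Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. \textbf{94} (2019), 273--345.

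\bibitem[PS17]{PS} R. Potrie and A. Sambarino, \emph{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. \textbf{209} (2017), 885--925.

\bibitem[Xu19]{Xu} B. Xu, \emph{Incompleteness of the pressure metric on the Teichm\"uller space of a bordered surface}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

\end{thebibliography}

\end{document}
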